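\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}_2^+(\R)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A rigid Schwarz lemma for the Teichm\"uller metric]{A rigid Schwarz lemma for the Teichm\"uller metric, in the interior and at the horoboundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Holomorphic maps between Teichm\"uller spaces do not increase the Teichm\"uller distance. We show that if the domain has complex dimension at least two, and the map preserves the distance between a single pair of points in general position, then it preserves all distances. Nothing is assumed about the rank of the map or the dimension of the target. We also prove a version at the horoboundary: a holomorphic self-map which satisfies Julia's inequality at a single generic Busemann point is an automorphism. As an application, every proper holomorphic self-map of a Teichm\"uller space of dimension at least two is an automorphism.
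\end{abstract}

\maketitle

\section{Introduction}

One use of the horofunction compactification is the study of maps which do not increase distances. Let $f$ be such a map, and let $(X_n)$ converge to a horofunction $\eta$. If the points $f(X_n)$ go to infinity as fast as the points $X_n$, up to an additive constant, then each of their accumulation points $\xi$ satisfies
\begin{equation}\label{eq:julia}
\xi\circ f\le \eta+C
\end{equation}
for some constant $C$. For holomorphic self-maps of the disk this is Julia's lemma, the boundary form of the Schwarz lemma. Royden \cite{Roy} proved that the Teichm\"uller metric is the Kobayashi metric, so both lemmas hold for holomorphic maps between Teichm\"uller spaces. Karlsson \cite{Kar} has used horofunctions to study the iteration of such maps.

The horofunctions of the Teichm\"uller metric were expressed through extremal length by Liu--Su \cite{LiuSu} and Walsh \cite{Wal}. Azemar \cite{Az} showed that from every point $X$ there is a unique ray $\Pi_X(\eta)$ along which a given horofunction $\eta$ decreases at unit speed. He also showed that Busemann points are not dense in the horoboundary, and Azemar--Fortier Bourque \cite{AFB} proved that they are nowhere dense. Azemar's argument rests on a term of the form $r\log r$, found by Markovic \cite{Mar}, which appears when a cylinder of a quadratic differential collapses. In this paper we show that the same logarithm makes the Schwarz and Julia lemmas rigid.

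Throughout, $\T$ and $\T'$ are the Teichm\"uller spaces of closed oriented surfaces $S$ and $S'$ with finitely many marked points. Dimensions are complex, and we always assume
\[
\dim\T\ge 2\qquad\text{and}\qquad\dim\T'\ge1 .
\]

\subsection{Equality in the Schwarz lemma}

In Section \ref{se:cylinders} we define, in terms of flat geometry, a set $\G$ of quadratic differentials on $S$. It is open, dense and of full measure. In moduli space, it is obtained from the principal stratum by removing finitely many proper $\GL$-invariant subvarieties. In particular, it contains every differential with dense orbit. We say that two distinct points of $\T$ are in \emph{general position} if the geodesic joining them is directed by an element of $\G$.

\begin{theorem}\label{th:schwarz}
Let $f\colon\T\to\T'$ be holomorphic. If $d(f(X),f(Y))=d(X,Y)$ for one pair of points $X,Y$ in general position, then $f$ is an isometric embedding. The same holds if $df$ preserves the length of one nonzero vector tangent to a geodesic directed by an element of $\G$.
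\end{theorem}

Benirschke--Serv\'an \cite{BS} proved that holomorphic isometric embeddings are induced by branched covers, up to the exceptional isomorphisms between Teichm\"uller spaces. Hence the maps in Theorem \ref{th:schwarz} are completely known. For example, if $S=S'$ has no marked points then $f$ is a mapping class.

The rigidity theorems of Royden \cite{Roy}, Earle--Kra \cite{EK}, Benirschke--Serv\'an \cite{BS} and Gekhtman--Greenfield \cite{GG} assume that the derivative of $f$, or its adjoint, is isometric on whole tangent or cotangent spaces. As far as we know, equality in a single direction has been studied only when $\T'$ is a disk. In that case the question is which Teichm\"uller disks are holomorphic retracts. Markovic \cite{Mar} found disks which are not, and so proved that the Carath\'eodory and Teichm\"uller metrics differ. Gekhtman--Markovic \cite{GM} showed that almost no disk is a retract. Apisa--Wright \cite{AW} restricted the loci of retracts, and Apisa--Aygun--Novikov--Zimmer \cite{AANZ} settled the question for almost every disk in each stratum, with five possible exceptions.

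Some condition on the pair of points is needed. By Kra \cite{Kra}, a Teichm\"uller disk is a retract whenever all unmarked zeros of its differential have even order. We do not determine which differentials outside $\G$ satisfy the conclusion of Theorem \ref{th:schwarz}. In a bounded convex domain of dimension at least two, the conclusion fails for every pair of points, by Lempert \cite{Lem}.

\subsection{Holomorphic maps at the horoboundary}

We call a Teichm\"uller ray \emph{transitive} if its differentials accumulate on every point of the moduli space of unit area quadratic differentials. Almost every ray is transitive, by the ergodicity theorem of Masur \cite{Mas} and Veech \cite{Vee}.

\begin{theorem}\label{th:julia}
Let $f\colon\T\to\T'$ be holomorphic, and let $\eta$ and $\xi$ be horofunctions of $\T$ and $\T'$ satisfying \eqref{eq:julia}.
\begin{enumerate}
\item If equality holds in \eqref{eq:julia} at a point $X$, and $\Pi_X(\eta)$ is directed by an element of $\G$, then $f$ is an isometric embedding.
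\item If $\eta$ is the Busemann point of a transitive ray and $\dim\T'\le\dim\T$, then $f$ is biholomorphic.
\end{enumerate}
\end{theorem}

In classical terms, the second part says that a self-map with a finite angular derivative at one generic boundary point is an automorphism. It leads to the following analogue of Alexander's theorem for the ball \cite{Ale}.

\begin{theorem}\label{th:proper}
If $\dim\T'=\dim\T$, then every proper holomorphic map $\T\to\T'$ is biholomorphic. In particular, every proper holomorphic self-map of the Teichm\"uller space of a closed surface of genus at least two is a mapping class.
\end{theorem}

\subsection{Outline of the paper}

Section \ref{se:background} contains the background and the definition of $\G$. In Section \ref{se:second} we measure, to second order, the loss of length near a Teichm\"uller disk on which $f$ is isometric. The measurements are nonnegative harmonic functions on the disk. They are built from the period functions used by Kra \cite{Kra} and McMullen \cite{McM}. When one of them vanishes, $f$ is isometric on a whole family of disks.

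In Section \ref{se:collapse} we show that vanishing for the core curve of a cylinder implies vanishing for an arc which crosses it. This is where the logarithm appears. In Section \ref{se:proof} we pass to a limit along a horocycle, as Markovic and Gekhtman--Markovic do for retractions. The loss in Harnack's inequality has the same order as the gain from twisting, so the limit retains information about the original map. This gives Theorem \ref{th:schwarz}. Theorems \ref{th:julia} and \ref{th:proper} are proved in Section \ref{se:boundary}.

\section{Background on Teichm\"uller spaces}\label{se:background}

\subsection{Period coordinates}

Let $\Q$ and $\Q'$ be the bundles of nonzero integrable holomorphic quadratic differentials over $\T$ and $\T'$. We write $\pi$ for both projections, and $\|q\|=\int|q|$ for the area. The \emph{singular points} of $q$ are its zeros and the marked points. A stratum is specified by their orders and by which of them are marked. In the \emph{principal} stratum all zeros are simple and all marked points are poles.

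Given $q$ on $X$, let $\hat X$ be the double cover on which $q=\omega^2$. It is disconnected if $q$ is already a square. Let $H$ be the anti-invariant part of $H^1(\hat X;\R)$, with the symplectic form $\langle u,v\rangle=\frac12\int u\wedge v$. Let $V$ be the anti-invariant part of the cohomology relative to the singular points. We pair elements of $V$ through their images in $H$. In the principal stratum $V=H$.

The class $x=[\omega]=a+ib\in V\otimes\C$ is a local holomorphic coordinate on the stratum, and we often use it to denote the differential. We have $\|q\|=\langle a,b\rangle$. The group $\GL$ acts linearly on the pair $(a,b)$. The geodesic and horocycle flows are $g_tx=e^ta+ie^{-t}b$ and $u_tx=x+tb$.

We pair $q$ with the tangent vector $\theta=[\mu]$ by $q(\theta)=-2i\int q\mu$, so that $|q(\theta)|\le2\|q\|\|\theta\|$. Consider a holomorphic family of double covers with marked branch points, carrying anti-invariant holomorphic forms $\omega$. With our normalization, Rauch's variational formula reads
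\begin{equation}\label{eq:rauch}
\omega^2(\dot X)=\langle\omega,\dot\omega\rangle .
\end{equation}
In particular $q(\dot X)=\langle x,\dot x\rangle$ within a stratum.

\subsection{Extremal differentials}

The Teichm\"uller disk of $q$ is $\tau_q(\lambda)=\pi(a+\lambda b)$, for $\lambda$ in the upper half-plane $\HH$. Its derivative at $i$ is
\[
\nu(q)=d\pi(\Im x)=\tfrac i2\,[\bar q/|q|],
\]
which has length $1/2$. Every differential $\varphi$ on the same surface satisfies
\begin{equation}\label{eq:norming}
\Re\varphi(\nu(q))\le\|\varphi\|,
\end{equation}
with equality only for the nonnegative multiples of $q$.

Fix a holomorphic map $f\colon\T\to\T'$. The pullback $f^*$ of covectors does not increase area. We call $q$ \emph{extremal} if $df$ preserves the length of $\nu(q)$, and we denote the set of extremal differentials by $Z$.

A holomorphic map $\HH\to\T'$ which is isometric on one pair of points, or on one nonzero tangent vector, is a Teichm\"uller disk \cite{Roy,EKK}. So either hypothesis of Theorem \ref{th:schwarz} says that $Z$ meets $\G$, and the conclusion says that $Z=\Q$. Consider the complex submanifold
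\[
L=\{(q,q')\in\Q\times\Q' : \pi(q')=f(\pi(q)),\ f^*q'=q\}.
\]
By \eqref{eq:rauch}, a holomorphic curve in $L$ which lies in a product of strata satisfies
\begin{equation}\label{eq:liouville}
\langle x,\dot x\rangle=\langle x',\dot x'\rangle .
\end{equation}

\begin{lemma}\label{le:psi}
A differential $q$ is extremal if and only if $(q,q')\in L$ for some $q'$ with $\|q'\|=\|q\|$. In that case $q'=\Psi(q)$ is unique and $f\circ\tau_q=\tau_{q'}$. The set $Z$ is closed and $\GL$-invariant, and $\Psi$ is continuous and equivariant.
\end{lemma}

\begin{proof}
If $q$ is extremal then $f\circ\tau_q=\tau_{q'}$ for some $q'$ with the same area as $q$. The differential $f^*q'$ has area at most $\|q\|$ and takes the value $\|q\|$ on $\nu(q)$, so it equals $q$ by \eqref{eq:norming}.

Conversely, any $q'$ as in the statement takes the value $\|q'\|$ on $df(\nu(q))$. Hence $q$ is extremal, and $q'$ is unique by \eqref{eq:norming}. The pairs in $L$ with equal areas form a closed set which projects properly and injectively to $\Q$. This gives closedness and continuity. Equivariance under rotations and scalings follows from the linearity of $f^*$. Equivariance under the maps $a+ib\mapsto a+\lambda b$ follows from $f\circ\tau_q=\tau_{q'}$.
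\end{proof}

\begin{definition}
A real class $v\in V$ is \emph{linear} at $x\in Z$ if there is a real class $v'$ such that, for all small $s\in\C$, we have $x+sv\in Z$ and $\Psi(x+sv)=\Psi(x)+sv'$ in the stratum of $\Psi(x)$.
\end{definition}

Suppose $v$ is linear at $x=a+ib$. By equivariance, every real combination of $v$, $a$ and $b$ is then linear at every point of the $\GL$-orbit of $x$.

\subsection{Collapsible cylinders}\label{se:cylinders}

Let $q$ be in the principal stratum. For a closed curve or saddle connection $\alpha$, let $\alpha^*\in V$ be the class dual to its anti-invariant lift.

\begin{definition}
A maximal cylinder of $q$ is \emph{collapsible} if one of its boundary circles is a single saddle connection from a zero $z$ to itself, and $z$ does not lie on the other boundary circle. We let $\G$ be the set of principal differentials for which the classes $\gamma^*$ of the core curves of collapsible cylinders, in all directions, span $V$.
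\end{definition}

A \emph{cross arc} of a collapsible cylinder is a saddle connection $\delta$ inside it, from $z$ to a singular point on the other boundary circle. Make the cylinder horizontal. Stretching and shearing it, and leaving its complement unchanged, gives differentials $q(s)$, where $s\in\HH$ is the holonomy of $\delta$. In period coordinates they form part of the line $x+\C\gamma^*$.

As $s$ tends to $0$ along a ray, the segments which cross the cylinder parallel to $\delta$ shrink to points. They end at distinct points of the loop at $z$, so their connected unions are stars centered on the other boundary. Only the star containing $\delta$ contains two singular points. Thus $\delta$ is the only saddle connection which shrinks. Its endpoints are distinct and $z$ is unmarked, so $q(s)$ converges in $\Q$ to a differential in which the two endpoints have merged. See \cite{MZ} for this standard degeneration.

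\begin{lemma}\label{le:G}
The set $\G$ is open and invariant under $\GL$ and the mapping class group. In moduli space, its complement in the principal stratum is a finite union of proper invariant subvarieties. In particular, $\G$ is connected and dense in $\Q$.
\end{lemma}

\begin{proof}
We first find one collapsible cylinder. Take a pants decomposition of $S$ and give its curves generic lengths. Each pair of pants has a metric ribbon graph spine with these boundary lengths. Its vertices are trivalent, except for a univalent vertex at each marked point. Joining the spines by cylinders gives a principal differential.

Since $\dim\T\ge2$, some pair of pants has two different curves $\alpha$ and $\gamma$ on its boundary, with $\alpha$ appearing once. Make $\alpha$ much longer than the other curves. That spine is then an edge with a loop at one or both ends, and the cylinder around $\gamma$ is collapsible.

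Let $E_q\subset V$ be the span of the classes of the collapsible cylinders of $q$. These cylinders persist under small deformations. So the set $\G_0$ where $\dim E_q$ is maximal is open and invariant, and $E_q\ne0$ is locally constant on it.

By Eskin--Mirzakhani--Mohammadi \cite{EMM}, a closed invariant subset of a stratum is a finite union of invariant subvarieties, each locally a finite union of complex linear subspaces. This applies to the complement of $\G_0$. The principal stratum is connected, so $\G_0$ is connected and dense, and every loop in the stratum can be pushed into $\G_0$. Hence $E$ extends to a flat subbundle of $V$ over the stratum in moduli space. By Wright \cite[Theorem 1.5]{Wri}, the image in absolute cohomology of the tangent bundle of an invariant subvariety is a simple flat bundle. Here that image is $V$, so $E=V$ and $\G_0=\G$.
\end{proof}

\section{The second variation along an extremal disk}\label{se:second}

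In this section $q\in Z$ is principal and has unit area. We write $x=a+ib$ for its periods, and $x'=a'+ib'$ for those of $q'=\Psi(q)$. The differential $q'$ may lie in any stratum.

\subsection{Period functions on the target}

Let $\T^+$ be the Teichm\"uller space of $S'$ with the unmarked zeros of odd order of $q'$ as additional marked points. Let $\tau^+$ be the disk of $q'$ in $\T^+$. The double cover associated with $q'$ extends to a holomorphic family over $\T^+$, with anti-invariant cohomology $H'$.

Let $\Lambda\subset H'$ be a real Lagrangian subspace containing the image of $b'$. The Hermitian form $\frac i2\langle u,\bar u\rangle$ is positive on holomorphic forms and vanishes on $\Lambda\otimes\C$, so these two subspaces are complementary. Hence for each $y\in\T^+$ there is a unique anti-invariant holomorphic form $\omega_y$ with class in $a'+\Lambda\otimes\C$. Define the holomorphic function
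\[
F(y)=F_\Lambda(y)=\langle a',\omega_y\rangle .
\]
Using \eqref{eq:rauch} and the fact that $\Lambda$ is isotropic, we get
\begin{equation}\label{eq:F}
dF=\omega_y^2,\qquad \|\omega_y^2\|=\Im F(y),\qquad F(\tau^+(\lambda))=\lambda .
\end{equation}

Near a point of $\tau^+$ we use coordinates $y=(Y,p)$. Here $Y\in\T'$, and $p=(p_1,\dots,p_k)$ records the positions of the additional points in local coordinates $\zeta$ which depend holomorphically on $Y$. Near the $j$th point,
\[
\omega_y=\bigl(e_j(y)+O(\zeta-p_j)\bigr)\frac{d\zeta}{\sqrt{\zeta-p_j}} .
\]
The map $e=(e_1,\dots,e_k)$ is holomorphic and vanishes on $\tau^+$. Wherever $e=0$, the differential $\omega_y^2$ is a covector on $\T'$. The vector $\partial/\partial p_j$ pairs with a quadratic differential through its residue, so
\begin{equation}\label{eq:vertical}
\partial F/\partial p_j=c\,e_j^2
\end{equation}
for a universal constant $c$.

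\begin{lemma}\label{le:branch}
Let $y(s)$ be a germ of holomorphic curve in $\T^+$ with $y(0)$ on $\tau^+$. There is a curve $y^*(s)$, holomorphic in some root of $s$, with the same projection to $\T'$, such that
\[
y^*(0)=y(0),\qquad e(y^*(s))=0,\qquad F(y^*(s))=F(y(s))+o(|s|^2).
\]
\end{lemma}

\begin{proof}
Write $y(0)=(Y_0,p^0)$. We claim that $p^0$ is an isolated zero of $e(Y_0,\cdot)$. Otherwise $e$ vanishes on a nonconstant holomorphic curve in that fiber. Differentiate $\omega_y$ along this curve, on the fixed surface $Y_0$. Since $e=0$, the derivative is $O(|\zeta-p_j|^{-1/2})\,d\zeta$, so it is holomorphic on the double cover. Its class lies in $\Lambda\otimes\C$, so it vanishes. Thus $\omega_y^2$ is constant, and so are its zeros of odd order, which is a contradiction.

Hence, for $Y$ near $Y_0$, the map $e(Y,\cdot)$ is a finite branched covering of a ball around $0$. Lift the segment from $e(y(s))$ to $0$ to a piecewise smooth path in the fiber, starting at $y(s)$. Along it $p-p^0=o(1)$, and both the size and the total variation of $e$ are $O(|s|)$. By \eqref{eq:vertical} and an integration by parts, $F$ changes along the path by
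\[
c\sum_j\Bigl(\bigl[e_j^2\,(p_j-p_j^0)\bigr]-2\int e_j\,(p_j-p_j^0)\,de_j\Bigr)=o(|s|^2).
\]
The zeros of $e$ over the projection of $y(s)$ form finitely many Puiseux branches. One of them therefore satisfies the estimate along a sequence $s\to0$. Since both sides are Puiseux series, it satisfies the estimate for all small $s$.
\end{proof}

\subsection{A harmonic family of quadratic forms}

Let $W\subset V$ be the symplectic complement of the plane spanned by $a$ and $b$. For $v\in W$ and $(\lambda,s)$ near $\HH\times\{0\}$, set
\[
Y(\lambda,s)=f(\pi(a+\lambda b+sv)).
\]
Choose locally a holomorphic lift $y(\lambda,s)$ to $\T^+$ with $y(\lambda,0)=\tau^+(\lambda)$. By \eqref{eq:F} and Lemma \ref{le:psi}, the derivative of $F(y(\lambda,s))$ at $s=0$ is $\langle a+\lambda b,v\rangle=0$. So we can write
\[
F_\Lambda(y(\lambda,s))=\lambda+\beta(\lambda)s^2+O(s^3).
\]
By \eqref{eq:vertical}, changing the lift changes the left side by $O(s^3)$. Hence $\beta$ is a well defined holomorphic function on $\HH$, and it is quadratic in $v$. We define
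\[
N_\Lambda(\lambda;v)=\Im\beta(\lambda),\qquad M(q,v)=\min_\Lambda N_\Lambda(i;v),
\]
and extend both to $V$ by projecting to $W$. If $q$ does not have unit area we rescale it first.

Two properties follow directly from the construction. First, replacing $q$ by $u_tq$ replaces $F_\Lambda$ by $F_\Lambda-t$. So the form $N_\Lambda(i;\cdot)$ of $u_tq$ is the form $N_\Lambda(t+i;\cdot)$ of $q$.

Second, say that $q'_n\to q'$ \emph{tamely} if the singular points of odd order of $q'_n$ converge bijectively to those of $q'$, with marked points corresponding to marked points. Convergence within a stratum is tame. Under tame convergence, $\T^+$ and $H'$ are eventually constant. Hence $N_\Lambda(i;v)$ and $M(q,v)$ are continuous in $(f,q,v,\Lambda)$ along sequences for which $q'$ converges tamely.

\begin{proposition}\label{pr:null}
For every $v\in V$ the following hold.
\begin{enumerate}
\item Each $N_\Lambda(\cdot\,;v)$ is a nonnegative harmonic function on $\HH$.
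\item If $M(q,v)=0$, then $x+sv\in Z$ for all small $s$, and $\Psi(x+sv)\to q'$ tamely as $s\to0$. Moreover, $v$ is linear at $x+sv$ for all small $s\neq0$.
\item If $v$ is linear at $x$, then $M(q,v)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By equivariance we may assume that $v\in W$. Fix $\lambda$ and apply Lemma \ref{le:branch} to $y(\lambda,s)$. We obtain covectors $\varphi_s=\omega_{y^*(s)}^2$ at $Y(\lambda,s)$, and a Puiseux series
\[
G(s)=F(y^*(s))=\lambda+\beta(\lambda)s^2+o(|s|^2).
\]
By \eqref{eq:F} we have $\|\varphi_s\|=\Im G(s)$ and $\varphi_s(\partial_sY)=G'(s)$.

Let $q_s=a+\lambda b+sv$. Then $df(\nu(q_s))=\Im\lambda\;\partial_\lambda Y+\Im s\;\partial_sY$. Since $\|f^*\varphi_s\|\le\|\varphi_s\|$, inequality \eqref{eq:norming} gives
\begin{equation}\label{eq:defect}
\Im G(s)-\Im\lambda\,\Re\varphi_s(\partial_\lambda Y)-\Im s\,\Re G'(s)\ge0 .
\end{equation}
Average over the circle $|s|=r$, traversed often enough for all terms to be single valued. The first two terms average to their values at $s=0$, which cancel. In the third, only the coefficient of $s^2$ in $G$ contributes. The average is therefore exactly $r^2\Im\beta(\lambda)$. This proves (1).

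Suppose now that $N_\Lambda(i;v)=0$. By the minimum principle $N_\Lambda(\lambda;v)=0$ for all $\lambda$, so \eqref{eq:defect} is an equality for all small $s$. Thus $f^*\varphi_s$ is a positive multiple of $q_s$, and it has the same area as $\varphi_s$. The multiple is real and holomorphic in a root of $s$, so it equals $1$.

By Lemma \ref{le:psi}, $q_s\in Z$ and $\Psi(q_s)=\varphi_s$. In particular $\varphi_s$ is single valued, hence holomorphic in $s$, and it lies in a single stratum for small $s\ne0$. The convergence as $s\to0$ is tame because $y^*(s)$ is continuous.

To get linearity, write locally $\Psi(x+(s_1+is_2)v)=A+iB$, where $A$ and $B$ are real classes depending on $(s_1,s_2)\neq0$. By equivariance,
\[
\Psi\bigl(a+\lambda b+(s_1+\lambda s_2)v\bigr)=A+\lambda B.
\]
We have just seen that this is holomorphic in $s_1+\lambda s_2$. That is,
\[
\partial_2A+\lambda(\partial_2B-\partial_1A)-\lambda^2\partial_1B=0 .
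\]
Using three values of $\lambda$ we get $\partial_2A=\partial_1B=0$ and $\partial_1A=\partial_2B$. The last class is then locally constant, which proves (2).

Finally, suppose that $\Psi(x+sv)=x'+sv'$ with $v'$ real. By \eqref{eq:liouville}, $v'$ is orthogonal to $a'$ and $b'$. Choose $\Lambda$ containing the images of $b'$ and $v'$. The differentials $x'+sv'$ define a lift to $\T^+$, along which $F_\Lambda=\langle a',x'+sv'\rangle$ is constant. Hence $\beta(i)=0$, which proves (3).
\end{proof}

\section{Collapsing a cylinder}\label{se:collapse}

In this section $q\in Z$ is principal and has a collapsible cylinder, with core curve $\gamma$ and cross arc $\delta$. Our goal is the following result.

\begin{proposition}\label{pr:cross}
If $M(q,\gamma^*)=0$, then $M(q,\delta^*)=0$.
\end{proposition}

The idea is that the line $x+\C\gamma^*$, which is straight in period coordinates, is transcendental near the point of $\Q$ where the cylinder collapses. An analytic set which contains it must contain the plane spanned by $\gamma^*$ and $\delta^*$. To apply this to $L$, we also need to control the degeneration of the image differentials.

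\begin{lemma}\label{le:plane}
If $\gamma^*$ is linear at $x$, then $\delta^*$ is linear at points of $x+\C\gamma^*$ arbitrarily close to $x$.
\end{lemma}

\begin{proof}
Consider the differentials $q(s)$ of Section \ref{se:cylinders}. Near the value of $s$ corresponding to $q$, the periods of $\Psi(q(s))$ are affine functions of $s$. Only countably many values of $s$ are isolated zeros of the affine function attached to some integral relative class. Choose $s_0$, as close as we like to the initial value, such that the segment $(0,s_0]$ avoids all of them.

Divide all periods by $s_0$ and write $s=\sigma s_0$. We obtain
\[
x(\sigma)=x_0+\sigma v,\qquad x'(\sigma)=x_0'+\sigma v',
\]
where $v$ and $v'$ are real and $v$ is a multiple of $\gamma^*$. The first path is defined for $\sigma\in(0,1]$, and the second for $\sigma$ near $1$. We will show that $\delta^*$ is linear at $x(1)$.

\smallskip
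\emph{Step 1: the image path extends to $(0,1]$.} Let $(\sigma_1,1]\subset(0,1]$ be the maximal interval on which $x'(\sigma)$ can be continued in its stratum. By analyticity, the pair $(x(\sigma),x'(\sigma))$ stays in $L$ and the two areas stay equal. So $x'(\sigma)=\Psi(x(\sigma))$. As $\sigma\to\sigma_1$ the differential $x(\sigma)$ converges in $\Q$, even if $\sigma_1=0$. By Lemma \ref{le:psi}, $x'(\sigma)$ converges in $\Q'$.

Call a set of at least two singular points which merge in this limit a \emph{cluster}. A cluster lies in a small disk which contains at most one marked point. We claim that its points are joined by a tree of horizontal saddle connections whose lengths tend to zero.

The imaginary part of $x'(\sigma)$ is constant. So piecewise affine maps on triangulations give a continuous family of homeomorphisms which preserve the singular points and the horizontal measured foliation. In particular, the horizontal saddle connections form a fixed finite set, and their lengths are affine in $\sigma$.

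Pick a point of the cluster, taking the marked one if there is one. There is a single homotopy class of paths in the disk from it to any other point of the cluster. The least transverse measure in this class is independent of $\sigma$. It is at most the flat length, which tends to $0$, so it vanishes. The geodesic representative realizes this least measure, so it consists of short horizontal saddle connections. These cannot form a cycle, since by Gauss--Bonnet a horizontal polygon cannot bound a disk with at most one marked point. This proves the claim.

If $\sigma_1>0$ there must be a cluster, so some period has an isolated zero at $\sigma_1$. This contradicts the choice of $s_0$. Hence $\sigma_1=0$, and the edges of the trees have lengths proportional to $\sigma$. The same description holds for $x(\sigma)$, whose only tree is $\delta$. Denote the two limits by $q_0$ and $q_0'$.

\smallskip
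\emph{Step 2: local models.} Take a singular point of $q_0$ or $q_0'$, of order $m$. By Hubbard--Masur \cite[Proposition 3.1]{HM}, every nearby differential has the form $P(\zeta)\,d\zeta^2$ on a disk $|\zeta|\le r$, in a coordinate which depends holomorphically on the differential. If the point is unmarked, $P$ is a monic polynomial of degree $m$ whose roots sum to zero. If it is marked, then it lies at $\zeta=0$ and $\zeta P(\zeta)$ is a monic polynomial of degree $m+1$. The second case follows from the first by pulling back under $\zeta\mapsto\zeta^2$.

Along our path, the singular points of $P(\zeta)\,d\zeta^2$ in $\C$ are joined by the horizontal tree of Step 1. This flat plane is therefore obtained by gluing half-planes along the tree. So the flat planes for different $\sigma$ are rescalings of one another. It follows that the normal form at time $\sigma$ is
\begin{equation}\label{eq:model}
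\varepsilon^mP_0(\zeta/\varepsilon)\,d\zeta^2,\qquad \varepsilon=\sigma^{2/(m+2)},
\end{equation}
for a fixed $P_0$. At points which do not come from clusters, $P_0=\zeta^m$.

Put $\sigma=t^K$, where $K$ is a common multiple of the numbers $m+2$. Let $\mathcal Y$ be the germ at $(0,q_0,q_0')$ of the set of triples $(t,q,q')$ such that $(q,q')\in L$ and all normal forms are given by \eqref{eq:model}. This is an analytic germ, and it contains the end of our path.

\smallskip
\emph{Step 3: periods.} For $t\neq0$ in a narrow sector around the positive axis, the points of $\mathcal Y$ lie in the same product of strata as our path. Relative cycles can be assembled from arcs outside the disks and arcs inside them. Take all of these to end at $\zeta=r$, except that one end of an inner arc is a singular point $\varepsilon\zeta_j$.

The periods of the outer arcs are holomorphic on $\mathcal Y$. Expanding $\sqrt{P_0}$ at infinity, we see that an inner arc has period
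\[
\sigma\int_{\zeta_j}^{r/\varepsilon}\sqrt{P_0}\,d\zeta=(\text{a holomorphic function of }t)-\rho\,\sigma\log\varepsilon .
\]
Here $\rho$ is the coefficient of $1/\zeta$ in the expansion, which is $0$ for odd $m$. For even $m$, the number $2\pi i\rho$ is the period of a loop around a horizontal tree, so it is real. Therefore
\begin{equation}\label{eq:periods}
(x,x')=R(t,q,q')+i\sigma\log\sigma\,(w,w'),
\end{equation}
where $R$ is holomorphic on $\mathcal Y$, and $w$ and $w'$ are fixed real classes. These are dual to combinations of the lifts of the circles around the clusters.

On the source there is one cluster. The lifts of its circle are homologous to the lift of $\delta$, up to sign, and $\rho\ne0$. So $w$ is a nonzero multiple of $\delta^*$. In particular $v$ and $w$ are independent, since $\langle\gamma^*,\delta^*\rangle\neq0$.

When $t=0$, the differentials $q$ and $q'$ lie in the strata of $q_0$ and $q_0'$, and $R$ records all their periods. So $R$ is locally injective on the set $t=0$.

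\smallskip
\emph{Step 4: analytic closure.} Let $\Gamma\subset\C\times\mathcal Y$ be the analytic germ of the points $(z,t,q,q')$ with
\[
R(t,q,q')=(x_0,x_0')+t^K(v,v')+z\,(w,w').
\]
By \eqref{eq:periods}, our path lies in $\Gamma$, with $z=-iKt^K\log t$. The projection of $\Gamma$ to the $(t,z)$-plane has a single point over the origin, so it is a finite map.

Some irreducible component of $\Gamma$ contains points of our path for a sequence $t\to0$. Its image is an analytic germ. This germ is not a curve, because $t^K\log t$ does not agree with a Puiseux series along any sequence tending to $0$. So the component has dimension two.

Near one of these points of our path, the period map sends the component injectively into the affine plane
\[
(x_0,x_0')+\C(v,v')+\C(w,w'),
\]
and hence onto an open subset of it. Thus the plane lies in $L$ near that point. By analytic continuation along the path, it also lies in $L$ near $(x(1),x'(1))$.

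By \eqref{eq:liouville} we have $\langle x(1),w\rangle=\langle x'(1),w'\rangle$. Since $w$ and $w'$ are real, this implies that $x(1)+zw$ and $x'(1)+zw'$ have the same area for all small $z$. By Lemma \ref{le:psi}, $w$ is linear at $x(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cross}]
By Proposition \ref{pr:null}(2), $\gamma^*$ is linear at $x+s\gamma^*$ for small $s\ne0$. By Lemma \ref{le:plane} and Proposition \ref{pr:null}(3), there is a sequence $s_n\to0$ with $M(x+s_n\gamma^*,\delta^*)=0$. The differentials $\Psi(x+s_n\gamma^*)$ converge tamely to $\Psi(q)$, so $M(q,\delta^*)=0$.
\end{proof}

\section{Rigidity in the interior}\label{se:proof}

\begin{proposition}\label{pr:core}
Let $q\in Z$ be principal, and let $\gamma$ be the core curve of a collapsible cylinder of $q$. Then $x+s\gamma^*\in Z$ for all small $s\in\C$.
\end{proposition}

\begin{proof}
We may assume that $q$ has unit area and that the cylinder is horizontal. By Proposition \ref{pr:null}(2), it is enough to show that $M(q,\gamma^*)=0$.

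By Minsky--Weiss \cite{MW}, a horocycle orbit spends a proportion of its time arbitrarily close to $1$ in a compact subset of its stratum in moduli space. Apply this to both $q$ and $q'=\Psi(q)$. We get times $t_n\to\infty$ and mapping classes $\phi_n$ and $\psi_n$ such that
\[
\phi_nu_{t_n}q\to q_\infty,\qquad \psi_nu_{t_n}q'\to q_\infty',
\]
within the respective strata. The maps $\psi_nf\phi_n^{-1}$ do not increase distances, so a subsequence converges to a holomorphic map $f_\infty$. The differential $q_\infty$ is extremal for $f_\infty$, with image $q'_\infty$. We write $M_\infty$ for the function $M$ of $f_\infty$.

Fix a cross arc $\delta$. Twisting it around the cylinder gives cross arcs $\delta_n$ of bounded length on $u_{t_n}q$, with
\[
\delta_n^*=\delta^*+k_n\gamma^*,\qquad k_n/t_n\to\kappa\ne0 .
\]
The horocycle flow preserves the height and the boundary of the cylinder. So, along a subsequence, the cylinders converge to a collapsible cylinder of $q_\infty$. The curves $\phi_n\gamma$ and $\phi_n\delta_n$ converge to its core curve $\gamma_\infty$ and to a cross arc $\delta_\infty$.

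Fix $\Lambda$. By continuity, $N_\Lambda(t_n+i;\delta_n^*)$ is bounded. By the Poisson representation and dominated convergence, every nonnegative harmonic function on $\HH$ is $o(t^2)$ at $t+i$. So $N_\Lambda(t_n+i;\delta^*)=o(t_n^2)$. The square root of $N_\Lambda(\lambda;\cdot)$ is a seminorm, and $\gamma^*=(\delta_n^*-\delta^*)/k_n$. Therefore $N_\Lambda(t_n+i;\gamma^*)\to0$, and
\[
M_\infty(q_\infty,\gamma_\infty^*)=0 .
\]
Proposition \ref{pr:cross} now gives $M_\infty(q_\infty,\delta_\infty^*)=0$.

On the other hand, Harnack's inequality gives, for every $\Lambda$ and all large $n$,
\[
N_\Lambda(t_n+i;\delta_n^*)\ge\frac{N_\Lambda(i;\delta_n^*)}{2t_n^2}=\frac12N_\Lambda(i;\delta_n^*/t_n).
\]
Take the minimum over $\Lambda$ and let $n\to\infty$. Since $\delta_n^*/t_n\to\kappa\gamma^*$, we obtain
\[
0=M_\infty(q_\infty,\delta_\infty^*)\ge\frac{\kappa^2}{2}M(q,\gamma^*). \qedhere
\]
\end{proof}

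\begin{proof}[Proof of Theorem \ref{th:schwarz}]
Let $x\in Z\cap\G$. Choose collapsible cylinders whose classes $\gamma_1^*,\dots,\gamma_l^*$ form a basis of $V$. They persist on a polydisk
\[
\Bigl\{x+\sum_js_j\gamma_j^* : |s_j|<\varepsilon\Bigr\}.
\]
On each disk obtained by varying a single $s_j$, the set $Z$ is closed, and it is open by Proposition \ref{pr:core}. Changing one coordinate at a time, we see that $Z$ contains the polydisk.

So $Z\cap\G$ is open and closed in $\G$, and it is nonempty by hypothesis. By Lemma \ref{le:G}, the closed set $Z$ is all of $\Q$. Thus $f$ is isometric on every Teichm\"uller disk, and any two points lie on such a disk.
\end{proof}

\section{Rigidity at the horoboundary}\label{se:boundary}

Near a generic boundary point, Theorem \ref{th:schwarz} applies to limits of translates of $f$. The following closing lemma will let us return from the limit to $f$. Its first step is the iteration argument of H.~Cartan.

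\begin{lemma}\label{le:closing}
If holomorphic maps $h_n\colon\T\to\T$ converge to the identity, then $h_n$ is the identity for all large $n$.
\end{lemma}

\begin{proof}
\emph{Step 1: vector fields.} Realize $\T$ as a bounded domain, and let $B_R$ be the closed Teichm\"uller ball of radius $R$ around a basepoint. Fix $R$. By Vitali's theorem, there is $\varepsilon_0>0$ such that a holomorphic self-map which moves the points of $B_1$ by at most $\varepsilon_0$ is $C^1$-close to the identity near $B_R$.

If $h$ moves the points of $B_1$ by at most $\varepsilon\le\varepsilon_0$, this applies to all iterates $h^j$ with $j\le\varepsilon_0/\varepsilon$. So for $X\in B_R$ and these $j$, the vector $h^{j+1}(X)-h^j(X)$ differs from $h(X)-X$ by at most half the length of the latter. Summing, and using that the domain is bounded, we get
\begin{equation}\label{eq:doubling}
\sup_{B_R}|h-\mathrm{id}|\le C_R\sup_{B_1}|h-\mathrm{id}|
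\end{equation}
for all $h$ close to the identity.

Suppose the lemma fails. By \eqref{eq:doubling}, positive multiples of $h_n-\mathrm{id}$ subconverge to a nonzero holomorphic vector field $\Theta$. Applying \eqref{eq:doubling} to the conjugates of $h_n$, we see that all translates of $\Theta$ by mapping classes satisfy the same inequality. So any sequence of translates, normalized on $B_1$, has a nonzero holomorphic limit.

\smallskip
\emph{Step 2: boundary values.} Let $\Phi(q)=q(\Theta)$. This is a nonzero holomorphic function on $\Q$, homogeneous of degree two in the periods. The distance is $C^1$ off the diagonal, and its derivative is given by the differentials of the connecting geodesic \cite{Ear}. The maps $h_n$ do not increase distances. Hence, for $x=a+ib$ of unit area, the vector field $\Phi(a+\lambda b)\,\partial_\lambda$ on $\HH$ does not increase the hyperbolic distance to first order.

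In the disk model such a field has the form $c-\bar c\zeta^2-\zeta p(\zeta)$ with $\Re p\ge0$. Unless it vanishes identically, it has finite nonzero nontangential limits almost everywhere. By Fubini's theorem, the limit
\[
\ell(x)=\lim_{t\to\infty}e^{-2t}\Phi(g_tx)
\]
exists and is nonzero for almost every $x$ of unit area. By Egorov's theorem, there is a compact set $E$ of positive measure on which the convergence is uniform and $\ell$ does not vanish.

\smallskip
\emph{Step 3: a limit which is constant on an unstable leaf.} Take a principal differential of unit area with a horizontal collapsible cylinder, and let $\delta$ be a cross arc. Take a small box $U$ around it in the unit area locus, on which $\delta$ is not horizontal. The box is foliated by plaques on which $b$ is constant. These are pieces of strong unstable leaves, and almost all of them are contracted by $g_{-t}$ as $t\to\infty$ \cite{Vee,For}. The contraction is uniform off a set of plaques of arbitrarily small measure.

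By ergodicity, there are times $t_n\to\infty$ for which the image of $g_{t_n}E$ in moduli space covers a definite proportion of $U$. So it covers a definite proportion of some plaque $P_n$ whose image under $g_{-t_n}$ has diameter tending to $0$. That image meets a bounded number of translates of $E$. Hence there are mapping classes $\phi_n$ such that the sets $E_n=P_n\cap\phi_ng_{t_n}E$ have measure bounded below.

The function $\ell$ is continuous on $E$. So $\Phi\circ\phi_n^{-1}$ is constant on $E_n$, up to a factor $1+o(1)$. By Step 1, the normalized translates $(\phi_n)_*\Theta$ subconverge to a nonzero holomorphic field $\Theta_\infty$. The function $\Phi_\infty(q)=q(\Theta_\infty)$ is constant on a Hausdorff limit of the sets $E_n$. This limit has positive measure in the closure of a plaque $\{\Im x=b\}$.

The plaque is an open subset of a real form of the complex hyperplane $\langle x,b\rangle=1$. So $\Phi_\infty$ is locally constant on that hyperplane. By homogeneity,
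\[
\Phi_\infty(x)=c\,\langle x,b\rangle^2,\qquad c\neq0 .
\]

Now collapse the cylinder almost completely, go around a small loop about the divisor where the endpoints of $\delta$ merge, and return. This is a loop in the principal stratum of $\Q$. By the Picard--Lefschetz formula, its monodromy is a nonzero power of the transvection along $\delta^*$. Since $\langle b,\delta^*\rangle\ne0$, it does not send $b$ to $\pm b$. This contradicts the fact that $\Phi_\infty$ is single valued on $\Q$.
\end{proof}

\begin{proposition}\label{pr:loss}
Let $\dim\T'\le\dim\T$, and let $f\colon\T\to\T'$ be holomorphic. Suppose that the loss $t-d(f(R(0)),f(R(t)))$ is bounded along a transitive ray $R$. Then $f$ is biholomorphic.
\end{proposition}

\begin{proof}
We use induction on $\dim\T'$. Write $R(t)=\pi(g_tq)$. By transitivity $q\in\G$, and there are $t_n\to\infty$ and mapping classes $\phi_n$ with $\phi_ng_{t_n}q\to q$. The loss is nondecreasing and bounded, so it converges. Therefore the maps $f_n=f\circ\phi_n^{-1}$ satisfy
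\begin{equation}\label{eq:noloss}
d\bigl(f_n(R(0)),f_n(R(t))\bigr)\to t\qquad\text{for every }t>0 .
\end{equation}

Suppose first that, along a subsequence, there are automorphisms $\psi_n$ of $\T'$ for which $\psi_nf_n(R(0))$ is bounded. This is always so when $\dim\T'=1$. Then $\psi_nf_n$ subconverges to a map $f_\infty$. By \eqref{eq:noloss} and Theorem \ref{th:schwarz}, $f_\infty$ is an isometric embedding. So the dimensions are equal and $f_\infty$ is biholomorphic. By Lemma \ref{le:closing}, $f_\infty^{-1}\psi_nf_n$ is the identity for large $n$, and hence $f$ is biholomorphic.

It remains to rule out the other case, in which $\dim\T'\ge2$ and $f_n(R(0))$ diverges in moduli space. After applying mapping classes and passing to a subsequence, these points converge to a noded surface. Let $\Delta$ be the pinched multicurve, and let $\T_\Delta$ be the product of the Teichm\"uller spaces of its complementary pieces.

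We use the holomorphic plumbing coordinates of \cite{EM} near this boundary stratum. They consist of a point of $\T_\Delta$ and, for each curve of $\Delta$, the logarithm of its plumbing parameter divided by $2\pi i$, which lies in $\HH$. On any fixed ball of $\T$, the maps $f_n$ shrink the curves of $\Delta$ uniformly. Minsky's product regions theorem \cite{Min} states that, where these curves are short, the Teichm\"uller distance is the maximum of the distances in the factors of $\T_\Delta\times\HH^{\Delta}$, up to a uniform additive constant. It is formulated in Fenchel--Nielsen coordinates. Over a compact subset of $\T_\Delta$, and close enough to the boundary stratum, the two coordinate systems differ by a uniformly bounded distance in the product metric; see \cite{Wol}.

Normalize the $\HH$-components of $f_n$ by automorphisms of $\HH$. All components are then locally bounded. So they subconverge to holomorphic maps from $\T$ to the factors, each of which is a Teichm\"uller space of dimension less than $\dim\T'$. By \eqref{eq:noloss}, for every $t$ one of the limit maps has loss at most a fixed constant at time $t$. Losses are nondecreasing, so a single limit map has bounded loss along $R$. By induction it is biholomorphic, which is impossible by dimension.
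\end{proof}

\begin{proof}[Proof of Theorem \ref{th:julia}]
Let $R$ be a ray along which $\eta$ decreases at unit speed. Since $\xi$ is $1$-Lipschitz, \eqref{eq:julia} gives
\[
d\bigl(f(R(0)),f(R(t))\bigr)\ge\xi(f(R(0)))-\xi(f(R(t)))\ge t+\xi(f(R(0)))-\eta(R(0))-C .
\]
For (1), take $R=\Pi_X(\eta)$. The right side is then $t$, and Theorem \ref{th:schwarz} applies. For (2), take the transitive ray defining $\eta$ and apply Proposition \ref{pr:loss}.
\end{proof}

The last proof begins with the Hopf lemma argument familiar from proper maps between balls \cite[Chapter 15]{Rud}.

\begin{proof}[Proof of Theorem \ref{th:proper}]
A proper holomorphic map $f$ between bounded domains of the same dimension is a finite branched covering. Fix $o\in\T$ and let $o'=f(o)$. By Krushkal \cite{Kru} (see also Miyachi \cite{Miy}), the function $\log\tanh d(o,\cdot)$ is plurisubharmonic. Hence
\[
u(Y)=\max_{f(X)=Y}\log\tanh d(o,X)
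\]
is a negative plurisubharmonic function on $\T'$. By properness, it is bounded away from $0$ on the closed unit ball around $o'$.

Apply the maximum principle on each Teichm\"uller disk through $o'$. We get $c>0$ such that $u(Y)\le c\log\tanh d(o',Y)$ whenever $d(o',Y)\ge1$. Therefore
\[
\log\tanh d(o,X)\le c\log\tanh d(o',f(X))
\]
for $X$ outside a compact set. Since $-\log\tanh s$ is asymptotic to $2e^{-2s}$, the difference $d(o,X)-d(o',f(X))$ is bounded on $\T$. Choosing $o$ to be the origin of a transitive ray, Proposition \ref{pr:loss} shows that $f$ is biholomorphic. The last assertion follows from Royden's theorem \cite{Roy} that the automorphisms are mapping classes.
\end{proof}

\end{document}
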